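\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\QDM}{\operatorname{QDM}}
\newcommand{\Eu}{\mathrm{Eu}}
\newcommand{\CF}{\mathsf{CF}}
\newcommand{\NE}{\overline{\mathrm{NE}}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\pt}{\mathrm{pt}}

\begin{document}
\title{Quantum cohomology along the minimal model program}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a decomposition theorem for the quantum $D$-module of a smooth projective $n$-fold along its minimal model program with scaling. No condition is imposed on the singularities of the intermediate models. Every atom that splits off before the pseudoeffective threshold occurs in a variety of dimension at most $n-2$, or in a resolution of a divisor contracted by the program. We apply this to flips of singular varieties and to non-uniruled varieties.
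\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper relates the atoms of quantum cohomology to the minimal model program in every dimension. The program passes through singular varieties, where Gromov--Witten theory is not available. We show that its birational stage nevertheless splits off only atoms of lower-dimensional varieties.

We first recall atoms and the known decomposition formulas. We then state the main theorem and its applications, and explain the idea of the proof.

\subsection{Atoms and standard flips}
Let $X$ be a smooth complex projective variety of dimension $n\ge2$. At a generic parameter $\tau$, the big quantum $D$-module splits according to the eigenvalues $u$ of quantum multiplication by the Euler vector field:
\[
\QDM(X)=\bigoplus_u\QDM(X)_u .
\]
The blowup formula of Iritani \cite{Ir} and the projective bundle formula of Iritani--Koto \cite{IK} identify summands belonging to different varieties. The resulting equivalence classes are the \emph{atoms} of Katzarkov--Kontsevich--Pantev--Yu \cite{KKPY}; see Section~\ref{sec:atoms}. The sum of the atoms of $X$ is its \emph{chemical formula} $\CF(X)$.

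The \emph{dimension} of an atom is the least dimension of a smooth projective variety in which it occurs. Modulo atoms of dimension at most $n-2$, the chemical formula is a birational invariant.

Gu--Yu--Yu \cite{GYY} decomposed the quantum $D$-module across a simple VGIT wall-crossing $X_-\dashrightarrow X_+$ with wall $S$. This is a standard flip of type $(r_+-1,r_--1)$, and their theorem gives
\begin{equation}\label{eq:GYY}
\CF(X_-)=\CF(X_+)+(r_--r_+)\CF(S).
\end{equation}
All varieties in these formulas are smooth. A minimal model program can leave the smooth category at its first step, and there is no classification of its steps in higher dimension.

\subsection{Decomposition along the minimal model program}
Let $\omega$ be an ample $\Q$-divisor on $X$, and put
\[
t_0(\omega)=\sup\{t\mid \omega+tK_X\text{ is pseudoeffective}\}\in(0,\infty].
\]
For rational $0<t<t_0(\omega)$, the program with scaling of $\omega$ produces a sequence of flips and divisorial contractions $X\dashrightarrow X_t$, after which $\omega+tK_X$ is semiample \cite{BCHM}. If $t_0(\omega)$ is finite, it is the time at which a Mori fibre space is reached.

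Give the Novikov variable $Q^\beta$ the valuation $\omega\cdot\beta$. The \emph{time} of an eigenvalue $u$ is the valuation of $u-\tau^0$, where $\tau^0$ is the unit coordinate of $\tau$. Let $\QDM(X)_{\ge t}$ be the sum of the summands of time at least $t$.

\begin{theorem}[Theorem~\ref{thm:main}]\label{thm:intro}
Let $0<t<t_0(\omega)$ be rational. In the decomposition
\[
\QDM(X)=\QDM(X)_{\ge t}\ \oplus\bigoplus_{\operatorname{time}(u)<t}\QDM(X)_u ,
\]
the atom of each summand $\QDM(X)_u$ has dimension at most $n-2$, or occurs in a resolution of a prime divisor contracted by $X\dashrightarrow X_t$.
\end{theorem}

\begin{remark}\leavevmode
\begin{enumerate}
\item Suppose that $X\dashrightarrow X_t$ consists of flips, or more generally that the contracted divisors are ruled. Then only the first alternative is needed. The whole birationally invariant part of $\CF(X)$ therefore remains in $\QDM(X)_{\ge t}$.
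\item Neither bound can be improved. Blowups along centres of codimension two show this for $n-2$. For $X=C\times\PP^1$ with $g(C)\ge1$, no divisor is contracted, and the one-dimensional atom of $C$ has time exactly $t_0(\omega)$.
\item We let $\tau$ range over the even cohomology. The proofs also work when $\tau$ ranges over the span of the Hodge classes, since both decomposition formulas restrict to that locus \cite{Ir2,KKPY}. So the results hold for Hodge atoms as well.
\item We do not prove the converse, that every step of the program produces an eigenvalue. Nor do we prove that $\QDM(X)_{\ge t}$ depends only on $X_t$. We do not know whether the second alternative in the theorem is ever needed.
\end{enumerate}
\end{remark}

The summands that split off have been computed in the following cases.

\begin{example}[Blowups and standard flips]
For a blowup they come from the centre \cite{Ir}, and for a simple VGIT wall-crossing they come from the wall \cite{GYY}. Shen--Shoemaker \cite{SS} computed the extremal spectrum of a standard flip.
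\end{example}

\begin{example}[Toric varieties]
Gonz\'alez--Woodward \cite{GW} decomposed the quantum cohomology of a toric orbifold along a toric minimal model program. The idea of reading valuations as times in the program is taken from their work. The singular models there are toric orbifolds, which have their own quantum cohomology.
\end{example}

\subsection{Applications: singular flips and non-uniruled varieties}
In Section~\ref{sec:singular} we extend the chemical formula to normal projective varieties. The following is a counterpart of \eqref{eq:GYY} for arbitrary flips.

\begin{corollary}[Corollary~\ref{cor:flip}]
Let $X_-\to Z\leftarrow X_+$ be a flip of normal projective $n$-folds. Then
\[
\CF(X_\pm)=\CF(Z)+\Delta_\pm ,
\]
where $\Delta_\pm$ are sums of atoms of dimension at most $n-1$. If $X_-$ is smooth, these atoms have dimension at most $n-2$, whatever the singularities of $X_+$.
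\end{corollary}

A smooth variety with nef canonical class has a single atom, for degree reasons \cite{KKPY}. Our next result extends this to all non-uniruled varieties, up to lower-dimensional atoms. It does not assume the existence of a minimal model.

\begin{corollary}[Corollary~\ref{cor:nonuniruled}]
Let $X$ be non-uniruled. Then $\tau^0$ is an eigenvalue, and its atom, called the \emph{main atom}, is a birational invariant of $X$. The atom of any other eigenvalue has dimension at most $n-2$, or occurs in a resolution of a prime divisor in the diminished base locus of $K_X$. If $n=3$, it is the atom of a point or a curve.
\end{corollary}

Thus an atom of dimension $n$ has only two possible origins. It is the main atom of a non-uniruled $n$-fold, or it occurs in a uniruled $n$-fold and does not split off before the Mori fibre space is reached. Resolutions of terminal minimal threefolds are studied by a different method in \cite[Chapter~5]{CKK}, as possible blowup centres in fivefolds.

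\subsection{Proof strategy of the main result}
We resolve the base locus of $\omega+tK_X$, and never work on $X_t$. This reduces Theorem~\ref{thm:intro} to a statement about one smooth divisor, with no positivity assumption on it.

For an atom $\alpha$ and a smooth projective variety $Y$, let $F_Y(v)$ be the monic polynomial whose roots are the numbers $u-\tau^0$, for the eigenvalues $u$ belonging to $\alpha$. Give $v$ the valuation $t$.

\begin{theorem}[Theorem~\ref{thm:divisor}]
Suppose that rational curves of $\omega$-degree at most $t$ do not cover $Y$, and that $F_Y$ has a unique term of least valuation, of curve class $\beta$. Then $\alpha$ occurs in every smooth prime divisor $D\subset Y$ with $D\cdot\beta<0$.
\end{theorem}

The proof uses $W=\operatorname{Bl}_{D\times\{0\}}(Y\times\PP^1)$. This is the master space of \cite{Ir}, taken for a centre of codimension one. It is the blowup of a $\PP^1$-bundle over $Y$ in two ways, both times along a copy of $D$. The exceptional divisors satisfy $E_1+E_2=\pi^*D$.

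Suppose that $\alpha$ does not occur in $D$. From the $\alpha$-part of the spectrum of $W$ we extract a nonzero Novikov series whose curve classes lie over $2\beta$. Each blowup formula shows that the minimum of the corresponding $E_i$ on these classes is zero. Hence $D\cdot\beta\ge0$.

\subsection{Outline}
Section~\ref{sec:prelim} recalls the two decomposition formulas and defines atoms. Section~\ref{sec:base} studies these formulas relative to a base. Section~\ref{sec:divisor} treats smooth divisors. Section~\ref{sec:mmp} proves the main theorem and its applications.

\section{Preliminaries}\label{sec:prelim}

Varieties are complex, projective and connected. They are smooth unless we say otherwise. Curve classes are taken up to numerical equivalence.

\subsection{Quantum cohomology and its spectrum}
Write an even cohomology class as $\tau=\tau^0+\tau'+\tau''$, with $\tau^0\in H^0(X)$, $\tau'\in H^2(X)$ and $\tau''\in H^{\ge4}(X)$. We set $\deg Q^\beta=-K_X\cdot\beta$ and $\deg z=1$. A coordinate on $H^{2k}(X)$ has degree $1-k$.

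By the string and divisor equations, the quantum product $\star$ depends only on $\tau''$ and the monomials
\[
x^\beta=Q^\beta e^{\tau'\cdot\beta}.
\]
Let $A_X$ be the graded domain whose homogeneous elements are the homogeneous formal sums $\sum_\beta c_\beta(\tau'')x^\beta$. Here $\beta$ runs over the integral classes in $\NE(X)$. Each nonzero $c_\beta$ is a weighted homogeneous polynomial of degree at most zero, and has degree zero only if it is constant.

The Euler vector field is $\Eu_X=c_1(X)+\sum_k(1-k)\tau_{(k)}$, where $\tau_{(k)}$ is the component of $\tau$ in $H^{2k}(X)$. The quantum $D$-module carries the connection
\[
\nabla_\phi=\partial_\phi+z^{-1}\phi\star,\qquad
\nabla_{\xi Q\partial_Q}=\xi Q\partial_Q+z^{-1}\xi\star,\qquad
\nabla_{z\partial_z}=z\partial_z-z^{-1}\Eu_X\star+\mu .
\]
Here $\partial_\phi$ differentiates $\tau$ in the direction $\phi$, the class $\xi$ lies in $H^2(X)$, and $\mu$ is the grading operator. Put
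\[
\chi_X(u)=\det\big(u-\Eu_X\star\mid H^{\mathrm{ev}}(X)\big),\qquad \deg u=1 .
\]
This is a monic homogeneous polynomial in $u-\tau^0$ over $A_X$. At $Q=0$ it is a power of $u-\tau^0$. A \emph{factor} of $X$ is a monic irreducible factor of $\chi_X$ in $\operatorname{Frac}(A_X)[u-\tau^0]$.

\begin{lemma}\label{lem:integral}
Every factor of $X$ is homogeneous and has coefficients in $A_X$.
\end{lemma}

\begin{proof}
The grading action of $\C^*$ permutes the finitely many factors. As $\C^*$ is divisible, it preserves each of them.

Let $C\supset\NE(X)$ be a strictly convex rational polyhedral cone. Consider the ring of formal power series in $\tau''$ and the $x^\beta$ with $\beta\in C$. It is the completion of a normal affine semigroup ring, hence is normal, and it contains $A_X$. The coefficients of a factor are integral over $A_X$, so they lie in this ring.

The expansions for two such cones agree, as one sees by passing to their intersection. The intersection of all these cones is $\NE(X)$, which proves the lemma.
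\end{proof}

\subsection{Blowups and $\PP^1$-bundles}
We call $g\colon V\to V'$ \emph{elementary} in the following two cases.
\begin{itemize}
\item[(B)] The map $g$ is the blowup of a smooth connected centre $Z$ of codimension $r\ge2$, with exceptional divisor $E$. Put $V_0=V'$ and $V_1=\dots=V_{r-1}=Z$, and let $\ell=-E$.
\item[(P)] The map $g$ is the projectivization of a vector bundle of rank two. Put $V_0=V_1=V'$, and let $\ell$ be a relative hyperplane class.
\end{itemize}
Let $q$ be the Novikov variable of a line contracted by $g$, and let $Q$ be the Novikov variable of $V'$. For a suitable integer $s$, form the graded completion
\[
R=\C[q^{\pm1/s}][\![Q,\tau]\!],\qquad \tau\in H^{\mathrm{ev}}(V).
\]
As in $A_{V'}$, we allow all integral classes in $\NE(V')$ as exponents of $Q$. The Novikov variables of $V$ embed in $R$ by
\begin{equation}\label{eq:novikov}
Q_V^d\longmapsto Q^{g_*d}q^{\ell\cdot d}.
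\end{equation}
A Novikov monomial of $V_i$ is pushed forward to $V'$, and then multiplied by the power of $q$ that restores its degree. A superscript $\circ$ denotes restriction to $Q=\tau=0$.

\begin{theorem}[{\cite[Theorem~5.18]{Ir}, \cite[Section~5]{IK}}]\label{thm:known}
Let $g$ be elementary. There are homogeneous changes of variables $\tau_i\in H^{\mathrm{ev}}(V_i)\otimes R$ and an isomorphism
\[
\Psi=\bigoplus_i\Psi_i\colon\QDM(V)\longrightarrow\bigoplus_i\tau_i^*\QDM(V_i)
\]
over $\C[z](\!(q^{-1/s})\!)[\![Q,\tau]\!]$. It preserves parity and commutes with the connections. Moreover:
\begin{enumerate}
\item The Jacobian of $\tau\mapsto(\tau_i)_i$ is invertible. Thus the components of the $\tau_i-\tau_i^\circ$ can replace those of $\tau$ as coordinates on $R$.
\item In case \textup{(B)}, the unit component of $\tau_i^\circ$ is zero for $i=0$, and is a nonzero multiple of $q^{1/(r-1)}$ for $i\ge1$. In case \textup{(P)}, the two unit components are $\pm2q^{1/2}$.
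\item If $V_i=V'$, then $\Psi_i^\circ$ is linear over $H^*(V')$, acting by cup product.
\end{enumerate}
\end{theorem}

Property (3) is read off from the explicit initial conditions in \cite[Section~5.8]{Ir} and \cite[Section~5]{IK}; the former are reproduced in \cite{Ir2}. They are built from pullbacks, pushforwards, multiplication by characteristic classes and operations on the equivariant parameter. All of these are $H^*(V')$-linear.

By homogeneity, the $H^2$-component of $\tau_i^\circ$ is a constant class. Substitution therefore defines ring homomorphisms $\tau_i^*\colon A_{V_i}[\tau^0]\to R$. Reducing the compatibility with $z\nabla_{z\partial_z}$ modulo $z$ gives
\begin{equation}\label{eq:chi}
\chi_V=\prod_i\tau_i^*\chi_{V_i}.
\end{equation}

\begin{lemma}\label{lem:separate}
Each $\tau_i^*$ is injective. For $i\ne j$, the polynomials $\tau_i^*\chi_{V_i}$ and $\tau_j^*\chi_{V_j}$ have no common root.
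\end{lemma}

\begin{proof}
Use the coordinates in Theorem~\ref{thm:known}(1). The map $\tau_i^*$ translates the variables $\tau^0$ and $\tau''$. It sends $x^\beta$ to a nonzero monomial in $Q,q$, times the exponential of the linear form $\beta$ on $H^2(V_i)$. Only finitely many $\beta$ give the same power of $Q$, and distinct exponentials are linearly independent. This proves injectivity.

Differentiation in the coordinate $\tau_i^0$ extends to an algebraic closure of $\operatorname{Frac}R$. It takes the value $1$ on the roots of $\tau_i^*\chi_{V_i}$, and the value $0$ on those of $\tau_j^*\chi_{V_j}$.
\end{proof}

\subsection{Atoms}\label{sec:atoms}
We use the following formal version of the definition in \cite{KKPY}.

\begin{definition}
Let $V\to V'$ be elementary. A factor $P$ of $V$ is \emph{linked} to a factor $P'$ of $V_i$ if $P$ and $\tau_i^*P'$ have a common root. An \emph{atom} is a class of factors for the equivalence relation generated by links and isomorphisms of varieties. It \emph{occurs} in $X$ if it contains a factor of $X$.
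\end{definition}

Over an algebraic closure of $\operatorname{Frac}A_X[\tau^0]$, and after completion in $z$, the generalized eigenspaces of $\Eu_X\star$ lift uniquely to summands $\QDM(X)_u$ of the connection; see \cite{HYZZ}. Roots of one factor give conjugate summands. Linked factors give summands which are isomorphic after the change of variables in Theorem~\ref{thm:known}.

By \eqref{eq:chi} and Lemma~\ref{lem:separate}, the multiplicity of a factor in $\chi_X$ depends only on its atom $\alpha$. Let $\chi_X^\alpha$ be the product of the distinct factors of $X$ that lie in $\alpha$, and set
\[
\CF(X)=\sum_\alpha(\deg_u\chi_X^\alpha)\,\alpha .
\]
For an elementary morphism we have
\begin{equation}\label{eq:alpha}
\chi_V^\alpha=\prod_i\tau_i^*\chi_{V_i}^\alpha .
\end{equation}
Indeed, both sides are monic and separable, and they have the same roots.

\begin{lemma}\label{lem:ruled}
Let $X$ have dimension $n$. Whether an atom of dimension at least $n-1$ occurs in $X$ depends only on the birational class of $X$. If $X$ is ruled, all its atoms have dimension at most $n-1$.
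\end{lemma}

\begin{proof}
The first assertion follows from \eqref{eq:alpha} and weak factorization \cite{AKMW}. For the second, replace $X$ by a birational model $X'\times\PP^1$ and apply case (P).
\end{proof}

\section{Decomposition formulas over a base}\label{sec:base}

In this section we compute how leading terms change under elementary morphisms. Fix a variety $B$, a real ample class $\omega$ on $B$, and a real number $t>0$. We assume that
\begin{equation}\label{eq:nocover}
\text{the rational curves $C\subset B$ with $\omega\cdot C\le t$ do not cover $B$.}
\end{equation}
This holds if $\omega+tK_B$ is pseudoeffective. A general member $C$ of a covering family is free, so in that case
\begin{equation}\label{eq:free}
\omega\cdot C\ge-tK_B\cdot C\ge2t .
\end{equation}

\subsection{Weights and fibre polynomials}
A \emph{model over $B$} is a surjective morphism $\pi\colon V\to B$ whose general fibre is a point or $\PP^1$. In the second case, $f$ denotes the class of that fibre. Define the \emph{fibre polynomial} by
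\[
p_V(u)=\begin{cases}u-\tau^0&\text{if the general fibre is a point},\\
(u-\tau^0)^2-4x^f&\text{if the general fibre is }\PP^1.\end{cases}
\]
We use the same symbol for a cohomology class on $B$ and its pullback.

Let $v$ be a variable of degree one. Give a term $c(\tau'')x^dv^k$ the \emph{weight} $\omega\cdot\pi_*d+kt$. For nonzero $G\in A_V[v]$, let $\nu(G)$ be the least weight of a term. Let $\ini G$ be the sum of the terms of that weight. The minimum exists because $B$ has finitely many integral classes in $\NE(B)$ of bounded degree. The function $\nu$ is a valuation, and $\ini$ is multiplicative.

Now let $V\to V'$ be an elementary morphism of models over $B$. Define $\nu$ and $\ini$ on $R[v]$ in the same way, giving $q$ and $\tau$ weight zero. Let $I_a\subset R$ be the ideal of elements of valuation greater than $a$. Write $\bar\tau_i$ for the part of $\tau_i$ of weight zero.

\begin{lemma}\label{lem:base}
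Suppose that $V_i=V'$.
\begin{enumerate}
\item The map $\tau_i^*$ preserves $\nu$, and $\ini(\tau_i^*G)=\bar\tau_i^*\ini G$ for $G\in A_{V'}[v]$.
\item For $\phi\in H^{\mathrm{ev}}(B)$, we have $\partial_\phi\bar\tau_i=\phi$.
\item In case \textup{(B)}, $p_V\equiv\tau_0^*p_{V'}$ modulo $I_t$. In case \textup{(P)}, $p_V(\tau_i^0)\in I_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
The coordinate change in Theorem~\ref{thm:known}(1) fixes $Q$, so it preserves every $I_a$. In the new coordinates, $\tau_i^*$ sends a nonzero term of class $d$ to a nonzero multiple of $Q^d$. This proves (1).

For the other assertions we consider two kinds of pairs $(\phi,a)$. Either $\phi\in H^{\mathrm{ev}}(B)$ is arbitrary and $a=0$, or $\phi=\pt_B$ is the point class and $a=t$.

\emph{Step 1: on any model over $B$, cup product with $\phi$ commutes with quantum multiplication, modulo terms of weight greater than $a$.} Consider a genus zero invariant of class $d$ with $\phi$ multiplying one insertion. If $\pi_*d=0$, all evaluation maps have the same composition with $\pi$. We may then move $\phi$ to any other insertion. If $\phi=\pt_B$ and $0<\omega\cdot\pi_*d\le t$, the invariant vanishes. Indeed, by \eqref{eq:nocover}, no stable map of class $d$ meets a general fibre. This proves the claim. Applying it to the unit also gives $\phi\star\equiv\phi\cup$.

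\emph{Step 2: $\Psi_i$ commutes with $\phi\cup$ modulo $I_a$.} By Step 1, the difference $\Xi=\Psi_i\phi-\phi\Psi_i$ is flat modulo $I_a$ in the directions of $\tau$ and $Q$. By Theorem~\ref{thm:known}(3), $\Xi^\circ=0$.

Suppose that $\Xi\ne0$ modulo $I_a$. Fix an ample integral class $\xi$ on $V'$, and choose a nonzero term $\Xi_{d,J}Q^d\tau^J$ with $\xi\cdot d+|J|$ minimal. If $J\ne0$, flatness in a variable dividing $\tau^J$ expresses $z\Xi_{d,J}$ through terms of lower order, all of which vanish. If $J=0$, then $d\ne0$, and flatness along $\xi Q\partial_Q$ gives
\[
z(\xi\cdot d)\,\Xi_{d,0}=\Xi_{d,0}\circ(\xi\cup)-(\xi\cup)\circ\Xi_{d,0}.
\]
The right side is a nilpotent operator applied to $\Xi_{d,0}$, so $\Xi_{d,0}=0$. Both cases are contradictions.

\emph{Step 3: conclusion.} Take $a=0$. Compatibility with $z\nabla_\phi$ and Steps 1 and 2 give
\[
(\partial_\phi\tau_i\star)\circ\Psi_i\equiv\Psi_i\circ(\phi\star)\equiv(\phi\cup)\circ\Psi_i \pmod{z,I_0}.
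\]
Since $\Psi_i$ is surjective, we can evaluate on a preimage of the unit. This proves (2).

Now take $\phi=\pt_B$ and $a=t$. The subspace $\pt_B\cup H^{\mathrm{ev}}(V)$ is the cohomology of the general fibre, embedded by pushforward. Modulo $I_t$, only curves in that fibre contribute to quantum multiplication on it. Hence $\Eu_V\star$ acts as it does for a point or $\PP^1$, with characteristic polynomial $p_V$. The same holds for $V'$.

By Step 2, $\Psi_i$ induces a surjection between these subspaces modulo $(z,I_t)$, and it intertwines the Euler operators. In case (B) the ranks agree, so the characteristic polynomials agree. In case (P) the target has rank one and eigenvalue $\tau_i^0$. Then (3) follows from the Cayley--Hamilton theorem.
\end{proof}

\subsection{Leading terms attached to an atom}
Fix an atom $\alpha$. For a model $V$ over $B$, define
\[
F_V(v)=\prod_{p_V(w)=0}\chi_V^\alpha(w+v).
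\]
By Lemma~\ref{lem:integral}, this is a homogeneous element of $A_V[v]$. If $V\to B$ is birational, then $F_V(v)=\chi_V^\alpha(\tau^0+v)$.

Extend $\nu$ to an algebraic closure $\mathbb K$ of $\operatorname{Frac}R$. Extend it further to $\mathbb K[v]$ by $\nu(\sum a_kv^k)=\min_k(\nu(a_k)+kt)$. Write $G\sim G'$ if $\nu(G-G')>\nu(G)$. For nonzero $h\in\mathbb K[u]$ and $w,w'\in\mathbb K$, we have
\begin{equation}\label{eq:shift}
\nu(w-w')>t\quad\Longrightarrow\quad h(w+v)\sim h(w'+v).
\end{equation}
To see this, factor $h$ and note that $\nu(v+b)\le t$ for every $b\in\mathbb K$.

If $p_V$ is quadratic, its roots have nonnegative valuation and their difference has valuation zero. Therefore any $w'$ with $\nu(p_V(w'))>t$ satisfies $\nu(w'-w)>t$ for exactly one root $w$ of $p_V$. This is also true if $p_V$ is linear.

\begin{proposition}\label{prop:blowup}
Let $V\to V'$ be a blowup of models over $B$, and suppose that $\alpha$ does not occur in the centre. Then
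\[
\ini F_V=\bar\tau_0^*\ini F_{V'},\qquad \nu(F_V)=\nu(F_{V'}).
\]
\end{proposition}

\begin{proof}
By \eqref{eq:alpha}, $\chi_V^\alpha=\tau_0^*\chi_{V'}^\alpha$. By Lemma~\ref{lem:base}(3), the roots of $p_V$ and $\tau_0^*p_{V'}$ can be matched so that their differences have valuation greater than $t$. Then \eqref{eq:shift} gives $F_V\sim\tau_0^*F_{V'}$. Now apply Lemma~\ref{lem:base}(1).
\end{proof}

\begin{proposition}\label{prop:bundle}
Let $P\to B$ be the projectivization of a rank two bundle, and let $m=\deg_u\chi_B^\alpha$. Then
\[
\ini F_P=(-16x^f)^m\cdot\bar\tau_0^*\ini F_B\cdot\bar\tau_1^*\ini F_B .
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:base}(3), there are roots $w_0,w_1$ of $p_P$ with $\nu(w_i-\tau_i^0)>t$. They are distinct by Theorem~\ref{thm:known}(2). Formula \eqref{eq:alpha} gives
\[
F_P(v)=\prod_{i,j\in\{0,1\}}(\tau_i^*F_B)(v+w_j-\tau_i^0).
\]
By \eqref{eq:shift}, the factor with $j=i$ is equivalent to $(\tau_i^*F_B)(v)$.

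For $j\ne i$, the argument is equivalent to $w_j-w_i$, which has valuation zero. All coefficients of $F_B$ except the leading one have positive valuation, since $F_B=v^m$ at $Q=0$. This factor is therefore equivalent to $(w_j-w_i)^m$. The formula follows from $(w_0-w_1)^2=16x^f$ and Lemma~\ref{lem:base}(1).
\end{proof}

\section{Atoms of smooth divisors}\label{sec:divisor}

\subsection{The elementary transformation}
Let $D\subset Y$ be a smooth prime divisor. Put
\[
P_1=Y\times\PP^1,\qquad W=\operatorname{Bl}_{D\times\{0\}}P_1 .
\]
Let $E_1\subset W$ be the exceptional divisor, and let $E_2$ be the strict transform of $D\times\PP^1$.

The elementary transformation of $P_1$ along $D\times\{0\}$ is $P_2=\PP(\mathcal O_Y\oplus\mathcal O_Y(D))$. Thus $W$ is also the blowup of $P_2$ along a copy of $D$ inside a section, and the exceptional divisor of this second blowup is $E_2$. Both centres have codimension two. For the projection $\pi\colon W\to Y$ we have
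\begin{equation}\label{eq:sum}
E_1+E_2=\pi^*D .
\end{equation}

\subsection{Comparison of the two blowups}

\begin{theorem}\label{thm:divisor}
Let $(Y,\omega,t)$ satisfy \eqref{eq:nocover}, and let $\alpha$ be an atom. Suppose that
\[
\ini F_Y=c(\tau'')\,x^\beta v^k
\]
for a single pair $(\beta,k)$. If $D\subset Y$ is a smooth prime divisor in which $\alpha$ does not occur, then $D\cdot\beta\ge0$.
\end{theorem}

\begin{proof}
Regard $P_1$, $P_2$ and $W$ as models over $B=Y$.

\emph{Step 1: a derivative that removes $c$.} Choose a monomial occurring in $c^2$. Let $\partial$ be the corresponding product of partial derivatives in the coordinates $\tau''$ of $Y$; if $c$ is constant, $\partial$ is the identity. Then $\partial(c^2)$ is a nonzero constant.

Consider a nonzero term $(\partial'c)(\partial''c)$ in the Leibniz expansion of $\partial(c^2)$. Both factors have degree at most zero, and their degrees add up to zero. So both factors are constants.

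Through pullback of cohomology classes, $\partial$ acts on $A_V$ for each model $V$ over $Y$. It treats the monomials $x^d$ as constants. By Propositions~\ref{prop:blowup} and~\ref{prop:bundle}, we can write
\[
\partial(\ini F_V)=v^{2k}G_V,\qquad V\in\{P_1,P_2,W\}.
\]
Here $G_V\in A_V$ is homogeneous, and all its curve classes push forward to $2\beta$.

\emph{Step 2: the series $G_P$ for $P=P_1$ or $P_2$.} Proposition~\ref{prop:bundle} gives
\[
\ini F_P=v^{2k}(-16x^f)^m\,\bar\tau_0^*(x^\beta)\,\bar\tau_1^*(x^\beta)\,c(\bar\tau_0'')\,c(\bar\tau_1'').
\]
By Lemma~\ref{lem:base}(2), differentiation along a class in $H^{\ge4}(Y)$ commutes with $\bar\tau_i^*$. In particular it kills $\bar\tau_i^*(x^\beta)$. Step 1 therefore gives
\[
G_P=\partial(c^2)\,(-16x^f)^m\,\bar\tau_0^*(x^\beta)\,\bar\tau_1^*(x^\beta).
\]
At $\tau=0$, this is a nonzero multiple of a single Novikov monomial of $P$. Call its class $\gamma$.

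The classes over $2\beta$ differ by multiples of $f$. The monomial $x^f$ has degree two, and the coordinates of $\tau''$ have negative degrees. By homogeneity,
\begin{equation}\label{eq:GP}
G_P=a_0x^\gamma+\sum_{j>0}a_j(\tau'')\,x^{\gamma+jf},\qquad a_0\in\C^* .
\end{equation}

\emph{Step 3: the series $G_W$.} Let $S$ be the set of curve classes occurring in $G_W|_{\tau=0}$. This set is defined in terms of $W\to Y$ and $\partial$, without choosing a blowdown. We claim that $S$ is nonempty and that
\begin{equation}\label{eq:min}
\min_{d\in S}E_i\cdot d=0\qquad\text{for } i=1,2 .
\end{equation}

Fix $i$, and work in the ring $R$ of the blowup $W\to P_i$. Its centre is isomorphic to $D$. Proposition~\ref{prop:blowup} and Lemma~\ref{lem:base}(2) thus give $G_W=\bar\tau_0^*G_{P_i}$.

The classes of weight zero on $P_i$ are the nonnegative multiples of $f$. So $\bar\tau_0|_{\tau=0}$ is a power series in $Q^f$, with Laurent polynomials in $q^{1/s}$ as coefficients. Substitute it into \eqref{eq:GP}. Since $\deg Q^f=2$ and $\deg q=1$, homogeneity gives
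\[
G_W|_{\tau=0}=\sum_{j\ge0}b_j\,Q^{\gamma+jf}q^{-2j},\qquad b_j\in\C .
\]
The coefficient $b_0$ is $a_0$ times the exponential of a complex number, so $b_0\ne0$. By \eqref{eq:novikov}, the $j$-th term corresponds to a class $d$ with $E_i\cdot d=2j$. This proves \eqref{eq:min}.

Finally, choose $d\in S$ with $E_2\cdot d=0$. By \eqref{eq:sum} and \eqref{eq:min},
\[
2D\cdot\beta=\pi^*D\cdot d=E_1\cdot d\ge0 . \qedhere
\]
\end{proof}

\section{Decomposition of quantum $D$-modules along the minimal model program}\label{sec:mmp}

\subsection{Proof of the main theorem}
Let $\omega$ be an ample $\Q$-divisor on $X$. Extend the valuation $\nu(x^\beta)=\omega\cdot\beta$ to an algebraic closure of $\operatorname{Frac}A_X$. The time of a root $u$ of $\chi_X$ is $\nu(u-\tau^0)$. The times of the roots of a given factor do not depend on the extension.

\begin{theorem}\label{thm:main}
Let $n=\dim X\ge2$, and let $t>0$ be a rational number such that $L=\omega+tK_X$ is big. Let $\alpha$ be an atom such that $\chi_X^\alpha$ has a root of time less than $t$. Then $\dim\alpha\le n-2$, or $\alpha$ occurs in a resolution of a prime divisor contained in the stable base locus of $L$.
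\end{theorem}

For $t<t_0(\omega)$, the divisor $L$ is big. It becomes semiample on $X_t$, with the same section ring. Every prime divisor in its stable base locus is therefore contracted by $X\dashrightarrow X_t$. So Theorem~\ref{thm:main} implies Theorem~\ref{thm:intro}.

\begin{proof}
Assume that $\dim\alpha\ge n-1$, and let $m=\deg_u\chi_X^\alpha$. The triple $(X,\omega,t)$ satisfies \eqref{eq:nocover}. By hypothesis,
\[
\nu(F_X)=\sum_{\chi_X^\alpha(u)=0}\min\{t,\nu(u-\tau^0)\}<mt .
\]

Choose a multiple of $L$ whose base locus is the stable base locus. Principalize its base ideal by a composition $g\colon Y\to X$ of blowups along smooth centres of codimension at least two. We obtain $g^*L\sim_\Q M+N$, with $M$ nef and $N$ effective. We may assume that the union $\Sigma$ of the support of $N$ and the exceptional locus is a simple normal crossing divisor. Each component of $\Sigma$ is exceptional, or is the strict transform of a divisor in the stable base locus.

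The atom $\alpha$ occurs in none of the centres. Apply \eqref{eq:alpha} and Proposition~\ref{prop:blowup} to each blowup, with base $X$. We find that $F_Y$ has degree $m$, and has a term involving $x^dv^j$ with
\[
g^*\omega\cdot d+jt<mt .
\]
Choose an effective exceptional divisor $G$ such that $-G$ is $g$-ample. For small rational $\epsilon>0$, the class $\omega_Y=g^*\omega-\epsilon G$ is ample, the inequality $\omega_Y\cdot d+jt<mt$ holds, and $tK_{Y/X}-\epsilon G$ is effective. Hence
\begin{equation}\label{eq:zariski}
\omega_Y+tK_Y\sim_\Q M+N',
\end{equation}
with $N'$ effective and supported on $\Sigma$.

Now take $Y$ as the base. Only finitely many pairs $(\beta,k)$ in $F_Y$ have bounded weight for $(\omega_Y,t)$. A small generic perturbation $(\omega',t')$ therefore has a unique minimizing pair $(\beta,k)$, and this pair also minimizes the weight for $(\omega_Y,t)$. By \eqref{eq:zariski} and \eqref{eq:free}, covering rational curves on $Y$ have $\omega_Y$-degree at least $2t$. So $(Y,\omega',t')$ satisfies \eqref{eq:nocover} when the perturbation is small.

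Minimality gives $\omega_Y\cdot\beta<(m-k)t$. Homogeneity of $F_Y$ gives $-K_Y\cdot\beta\ge m-k$, because the coefficient of $x^\beta v^k$ has degree at most zero. Consequently
\[
(\omega_Y+tK_Y)\cdot\beta<0 .
\]
By Lemma~\ref{lem:integral}, $\beta\in\NE(Y)$, so $M\cdot\beta\ge0$. It follows from \eqref{eq:zariski} that $D\cdot\beta<0$ for some component $D$ of $\Sigma$. By Theorem~\ref{thm:divisor}, $\alpha$ occurs in $D$.

If $D$ were exceptional, it would be ruled, and Lemma~\ref{lem:ruled} would give $\dim\alpha\le n-2$. Hence $D$ is a resolution of a prime divisor in the stable base locus of $L$.
\end{proof}

\subsection{Singular varieties and flips}\label{sec:singular}
Let $Z$ be a normal projective variety of dimension $n\ge2$, and let $g\colon Y\to Z$ be a resolution. The classes contracted by $g$ form a face of $\NE(Y)$. Deleting all terms $x^\beta$ with $g_*\beta\ne0$ is therefore a ring homomorphism. Apply it to $\chi_Y^\alpha$, and let $m_\alpha(Y/Z)$ be the multiplicity of $\tau^0$ as a root of the result.

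Fix ample Cartier divisors $A$ on $Y$ and $H$ on $Z$, and put $\omega_N=A+Ng^*H$. For a fixed integer $t>0$, the sheaf $g_*\mathcal O_Y(A+tK_Y)\otimes\mathcal O_Z(NH)$ is globally generated when $N$ is large. Thus, for $N\gg0$,
\begin{equation}\label{eq:relative}
\omega_N+tK_Y\text{ is big, and its stable base locus lies in }\operatorname{Exc}(g).
\end{equation}

\begin{proposition}
The sum $\CF(Z)=\sum_\alpha m_\alpha(Y/Z)\,\alpha$ is independent of the resolution. For smooth $Z$, it is the usual chemical formula.
\end{proposition}

\begin{proof}
By weak factorization over $Z$, it suffices to compare $Y$ with a blowup $V\to Y$. Apply Lemma~\ref{lem:base}(3) with base $(Y,\omega_N,t)$, which is allowed by \eqref{eq:relative}. It shows that $\tau_0^0-\tau^0$ has no term $Q^\beta$ with $g_*\beta=0$ and $A\cdot\beta\le t$. Since $t$ is arbitrary, $\tau_0^0=\tau^0$ after deleting the non-contracted classes.

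Now use \eqref{eq:alpha}. The proof of Lemma~\ref{lem:separate} shows that $\tau_0^*$ remains injective after the deletion. So the factor with $i=0$ contributes $m_\alpha(Y/Z)$ to the multiplicity of $\tau^0$. The other factors contribute nothing: by Theorem~\ref{thm:known}(2), they do not vanish at $u=\tau^0$ even when $Q=\tau=0$.

For smooth $Z$, take $Y=Z$. The deletion then sets $Q=0$, and every root becomes $\tau^0$.
\end{proof}

\begin{corollary}\label{cor:flip}
Let $X\to Z$ be a birational morphism of normal projective $n$-folds, and let $Y\to X$ be a resolution. Then $\CF(X)-\CF(Z)$ has nonnegative coefficients. Each atom in it has dimension at most $n-2$, or occurs in a resolution of a prime divisor of $Y$ that is exceptional over $Z$.

In particular, for a flip $X_-\to Z\leftarrow X_+$, the atoms of $\CF(X_\pm)-\CF(Z)$ have dimension at most $n-1$. If $X_-$ is smooth, they have dimension at most $n-2$.
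\end{corollary}

\begin{proof}
The deletion over $X$ is a specialization of the deletion over $Z$. Hence $m_\alpha(Y/X)\ge m_\alpha(Y/Z)$.

Suppose that the inequality is strict. Then a non-leading coefficient of $\chi_Y^\alpha$, as a polynomial in $u-\tau^0$, has a term whose class $\beta$ is contracted over $Z$. Choose an integer $t>A\cdot\beta$, and then $N$ as in \eqref{eq:relative}. For $\omega_N$, this coefficient has valuation less than $t$. So some root has time less than $t$, and Theorem~\ref{thm:main} applies.

For a flip, take a common resolution $Y$ of $X_-$ and $X_+$. Since $X_-\to Z$ is small, a divisor exceptional over $Z$ is exceptional over $X_-$. If $X_-$ is smooth, such a divisor is ruled \cite[VI.1.2]{Ko}, and we apply Lemma~\ref{lem:ruled}.
\end{proof}

If $X_+$ is smooth, then $\CF(X_+)=\CF(Z)$. Indeed, $K_{X_+}$ is positive on the nonzero contracted classes, whereas each class in a non-leading coefficient of $\chi_{X_+}^\alpha$ is $K_{X_+}$-negative by homogeneity. In the situation of \eqref{eq:GYY}, we therefore have $\Delta_+=0$ and $\Delta_-=(r_--r_+)\CF(S)$.

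\subsection{Non-uniruled varieties}

\begin{corollary}\label{cor:nonuniruled}
Let $X$ be a non-uniruled variety of dimension $n\ge2$.
\begin{enumerate}
\item The polynomial $u-\tau^0$ is a factor of $X$, and its atom is a birational invariant.
\item The atom of any other factor has dimension at most $n-2$, or occurs in a resolution of a prime divisor in the diminished base locus of $K_X$.
\item If $n=3$, the atom of any other factor is the atom of a point or a curve. In particular, every root of $\chi_X$ other than $\tau^0$ has multiplicity at most two.
\end{enumerate}
\end{corollary}

\begin{proof}
Genus zero invariants of nonzero degree with a point insertion vanish. Hence $\Eu_X\star\pt=\tau^0\pt$, and $u-\tau^0$ is a factor. Condition \eqref{eq:nocover} holds on $X$ for every $t$. So Lemma~\ref{lem:base}(3) gives $\tau_0^0=\tau^0$ for every blowup of $X$, and the two factors $u-\tau^0$ are linked. Weak factorization now proves (1).

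The class $K_X$ is pseudoeffective \cite{BDPP}. Fix an ample $\Q$-divisor $\omega$. Then $\omega+tK_X$ is big for every rational $t>0$, and its stable base locus lies in the diminished base locus of $K_X$. The roots of any factor other than $u-\tau^0$ have finite time. Applying Theorem~\ref{thm:main} with $t$ large proves (2).

The divisors obtained in this way are contracted by the minimal model program, so they are uniruled \cite{Ka}. A uniruled complex surface is ruled. For $n=3$, Lemma~\ref{lem:ruled} therefore shows that the atoms in (2) have dimension at most one. The even cohomology of a point or a curve has dimension at most two, which gives the bound on multiplicities.
\end{proof}

In particular, if $\CF(X)$ contains two atoms of dimension $\dim X$, counted with multiplicity, then $X$ is uniruled.

\begin{thebibliography}{99}

\bibitem{AKMW} D.~Abramovich, K.~Karu, K.~Matsuki and J.~W{\l}odarczyk, \emph{Torification and factorization of birational maps}, J. Amer. Math. Soc. 15 (2002), 531--572.

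\bibitem{BCHM} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010), 405--468.

\bibitem{BDPP} S.~Boucksom, J.-P.~Demailly, M.~P\u{a}un and T.~Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013), 201--248.

\bibitem{CKK} L.~F.~Cavenaghi, L.~Katzarkov and M.~Kontsevich, \emph{$9\frac12$ lectures in atom theory}, arXiv:2612.15096.

\bibitem{GW} E.~Gonz\'alez and C.~Woodward, \emph{Quantum cohomology and toric minimal model programs}, Adv. Math. 353 (2019), 591--646.

\bibitem{GYY} Z.~Gu, S.~Yu and T.~Y.~Yu, \emph{Quantum cohomology of variations of GIT quotients and flips}, arXiv preprint, August 2025.

\bibitem{HYZZ} T.~Hinault, T.~Y.~Yu, C.~Zhang and S.~Zhang, \emph{Decomposition and framing of F-bundles and applications to quantum cohomology}, arXiv:2411.02266.

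\bibitem{Ir} H.~Iritani, \emph{Quantum cohomology of blowups}, arXiv:2307.13555.

\bibitem{Ir2} H.~Iritani, \emph{Notes on the decomposition theorem for blowups}, arXiv:2604.10028.

\bibitem{IK} H.~Iritani and Y.~Koto, \emph{Quantum cohomology of projective bundles}, arXiv:2307.03696.

\bibitem{KKPY} L.~Katzarkov, M.~Kontsevich, T.~Pantev and T.~Y.~Yu, \emph{Birational invariants from Hodge structures and quantum multiplication}, arXiv:2508.05105.

\bibitem{Ka} Y.~Kawamata, \emph{On the length of an extremal rational curve}, Invent. Math. 105 (1991), 609--611.

\bibitem{Ko} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem{SS} Y.~Shen and M.~Shoemaker, \emph{Quantum spectrum and Gamma structure for standard flips}, arXiv:2502.08762.

\end{thebibliography}

\end{document}
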